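\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Compl}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\less}{\lesssim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Generic regularity and scattering for wave maps]{Generic regularity
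and scattering for charge one equivariant critical wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 35L71, 35B44, 35B40}
\keywords{Wave maps, generic regularity, scattering, instability of blow-up}

\begin{abstract}
We determine the generic behavior, at every energy, of wave maps
$\R^{2+1}\to S^2$ which commute with rotations. In degree zero, the data
whose solutions are global and scatter form an open dense subset of the
energy space. In degree one, generic data lead to global solutions which
split into a single harmonic map and a free wave. Thus no finite time
blow-up in this class is stable in the energy topology. Nevertheless,
blow-up data are dense among the data that do not scatter. The proof treats
the equation as an evolution in the radial variable, and uses rapid
oscillations of small energy to hold a collapsed bubble at an arbitrarily
small positive size.
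\end{abstract}

\maketitle

\section{Introduction}

A wave map $U:\R^{2+1}\to S^2\subset\R^3$ is a solution of
$U_{tt}-\Delta U=(|\nabla U|^2-|U_t|^2)U$. It is equivariant of charge one
if $U(t,r,\theta)$ is obtained by rotating a profile $u(t,r)\in S^2$ through
the angle $\theta$ about the poles $\bN=(0,0,1)$ and $\bS=-\bN$. Put
$X=\bN-u_3u$ and $g=|X|=(1-u_3^2)^{1/2}$, and let $D$ be the covariant
derivative of the sphere. The profile satisfies
\begin{equation}\label{eq:wm}
D_tu_t=D_ru_r+\frac{u_r}{r}+\frac{u_3X}{r^2},
\end{equation}
and the conserved, scale invariant energy is
\[
E=\pi\int_0^\infty e\,r\,dr,\qquad e=|u_t|^2+|u_r|^2+\frac{g^2}{r^2}.
\]
If $u=(\sin\psi,0,\cos\psi)$ stays on one great circle, we call the map
\emph{co-rotational}; then \eqref{eq:wm} is a scalar equation for $\psi$. We
do not impose this further restriction. In the stereographic coordinate
\[
w=\frac{u_1+iu_2}{1+u_3}
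\]
the harmonic maps are $Q_\sigma$: $w=\sigma r$, with $\sigma\in\Compl$. For
$\sigma\ne0$ they have energy $4\pi$ and size $1/|\sigma|$, while $Q_0=\bN$.

Let $\calH$ be the space of finite energy data $u[0]=(u,u_t)|_{t=0}$ with
$u=\bN$ at $r=0$. It is complete for the $\dot H^1\times L^2(\R^2)$ distance
between the associated maps. It is the disjoint union of two open sets
$\calH_0$ and $\calH_1$, in which $u$ tends to $\bN$, respectively $\bS$, as
$r\to\infty$. The index is the degree of the map. We write $T_+$ for the
forward lifespan. A datum \emph{scatters} if $T_+=\infty$ and
$\|\nabla_{t,x}(U-\varphi)(t)\|_{L^2}\to0$ as $t\to\infty$ for some finite
energy solution of $\Box\varphi=0$.

Small data are globally regular \cite{Tao}, \cite{Tat}, and large data can
fail to be regular only by concentrating a harmonic map \cite{Str},
\cite{StT}. In degree zero all solutions of energy below $8\pi$ scatter
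\cite{CKLS}, \cite{LO}. Krieger, Schlag and Tataru \cite{KST} proved that
charge one singularities do occur, with a bubble of size $(T_+-t)^{1+\nu}$;
see \cite{RS} for higher charges. Rapha\"el and Rodnianski \cite{RR} found a
blow-up regime which is stable among co-rotational maps, in a topology
stronger than the energy. For small $\nu$, solutions of the type built in
\cite{KST} are shown in \cite{KM}, \cite{KMS} to persist under classes of
smoother perturbations. Many other behaviors are now known \cite{Rod},
\cite{JLR}, \cite{Je}, \cite{Pi}, and other targets are treated in
\cite{Col}. Every co-rotational solution resolves into bubbles and radiation
\cite{DKMM}, \cite{JL}.

These results do not say what a \emph{typical} large solution does.
Co-rotational computations point to blow-up \cite{BCT}. On the other hand,
once the phase of $\sigma$ is free to move, it is expected to destabilize
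the collapse. This has been discussed for Landau--Lifshitz and Schr\"odinger
flows in \cite{BW}, \cite{MRR}, and it is posed as an open problem for the
solutions of \cite{RR} in \cite[Remark 1.6]{Kim}. Our aim is to identify the
generic dynamics in all of $\calH$, with no assumption on the energy or on
the nature of the singularities.

\begin{theorem}\label{Main}
a) The data which scatter form an open and dense subset of $\calH_0$.

b) For all data in a dense $G_\delta$ subset of $\calH_1$ one has
$T_+=\infty$ and
\[
U[t]=(Q_{\sigma(t)},0)+\varphi[t]+o(1)\quad\text{in }\dot H^1\times L^2
\text{ as }t\to\infty,
\]
where $\varphi$ is a finite energy free wave and $t|\sigma(t)|\to\infty$.

c) Every datum in $\calH$ which does not scatter, in particular every datum
in $\calH_1$, is a limit in $\calH$ of data with $T_+<\infty$.
\end{theorem}

By time reversal, a) and b) hold in both time directions simultaneously. A
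generic solution therefore never becomes singular, and it keeps only the
number of bubbles that its degree requires. All the remaining energy is
radiated. In particular, every equivariant blow-up solution of charge one,
including those of \cite{KST} and \cite{RR}, is a limit of global solutions.
By c), there is nevertheless no open set of global solutions in degree one.

The theorem concerns the energy topology. Our perturbations have high
frequency, so there is no conflict with the stability results quoted above.
We do not prove genericity in smoother topologies or without equivariance.

We construct the perturbations by prescribing $\sigma(t)=w_r(t,0)$ on the
axis and solving the equation \emph{sideways}, with $r$ as the evolution
variable. This device is classical in one-dimensional control theory, see
\cite{SZ}. Every smooth $\sigma$ produces a smooth wave map, so the whole
problem is to keep the Cauchy data close to the given ones. As in
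Christodoulou's work on naked singularities \cite{Chr}, each modification is
made outside a past light cone. We therefore never need to estimate the flow
near a singular solution.

The main new point is that a bubble can be \emph{hidden}. Let $z=1/\sigma$
be small. The first correction to the profile $Q_{1/z}$, a complex version
of the one in \cite{KST}, shows that outside the bubble $W=1/w$ satisfies
\[
W_r+\frac Wr\approx\Big(\log\frac r{|z|}-\frac12\Big)\ddot z
-\frac{\dot z^2}{2z}.
\]
If $z$ has size $\omega^{-2}$ and oscillates with frequency $\omega$, the
right-hand side has the same time average as $|\dot z|^2/2\bar z$. This
average is of order one, while the oscillating part carries no energy in the
limit $\omega\to\infty$. The effect resembles that of Kapitza's pendulum
\cite[\S30]{LL}. It lets a bubble of vanishing size sit on a smooth wave map
$W\approx f(t)r$, provided $z$ points in the direction of $f$. A smooth
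curve $f$ in the plane can be moved off the origin. This is the only place
where we need to leave the co-rotational class.

Sections~\ref{sec:away}--\ref{sec:hidden} show that solutions in which
bubbles disappear and reappear in a standard way are limits of regular ones.
Sections~\ref{sec:cone} and~\ref{sec:capture} show that any bubble can be
made to disappear in this way at arbitrarily small cost, and that two hidden
bubbles can be made to annihilate. For the latter we use the threshold
solution of Rodriguez \cite{Rod}. Section~\ref{sec:proof} concludes by
minimizing the energy which has not been radiated.

\section{The equation away from the axis}\label{sec:away}

In the null coordinates $p=r+t$, $q=r-t$, equation \eqref{eq:wm} reads
\begin{equation}\label{eq:null}
u_{pq}=-(u_p\cdot u_q)u-\frac{u_p+u_q}{4r}-\frac{u_3X}{4r^2}.
\end{equation}
A \emph{solution} on a region in $\{r>0\}$ is a map into $S^2$ satisfying
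\eqref{eq:null} with $u,u_p,u_q,u_{pq}\in L^2_{\rm loc}$. Unless stated
otherwise, convergence of solutions refers to these norms on compact subsets
of $\{r>0\}$. It says nothing about the axis.

We use the standard one-dimensional theory, see \cite{Gu}, \cite{GV}. One may
prescribe $H^1$ data on two adjacent sides of a characteristic rectangle, or
$H^1\times L^2$ data on a segment of $t={\rm const}$ or of $r={\rm const}$.
In each case there is a unique solution in the part of the domain of
determinacy where $r>0$. The solution and its traces on all these lines
depend continuously on the data, and the same is true in $C^k$. Indeed, the
bound
$\|u_pv_q\|_{L^2}\le\|\sup_q|u_p|\|_{L^2_p}\|\sup_p|v_q|\|_{L^2_q}$
gives a contraction on small rectangles, and the linear inequalities
\eqref{eq:ab} below allow one to iterate.

For an interval $I$ and a time $T>0$ we define subsets of $\{r>0\}$ by
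\[
\Delta(I)=\{p\in I,\ -q\in I\},\qquad \Omega_T=\{0<p\le T\},\qquad
D_T=\{p>0,\ q>-T\}.
\]
Two solutions \emph{agree up to $T$} if they coincide on
$\Omega_T\cap\{t\ge0\}$. The one-dimensional theory provides two operations.

\emph{Splicing.} Let $0\le T_0<T<T'$. Solutions on $\Omega_T$ and on
$\Delta([T_0,T'])$ which coincide on $\Delta([T_0,T])$ have a unique common
extension to $\Omega_{T'}$, and it depends continuously on both. One solves
the characteristic problem in $T\le p\le T'$, $q\ge-T_0$. Solutions on two
overlapping sets $\Delta(I)$ are spliced in the same way.

\emph{Completion.} Let $v$ be a solution on $\Omega_T$, and extend $v[0]$
from $(0,T]$ to an element of $\calH$. There is a unique solution on $D_T$
with these data which agrees with $v$ up to $T$. It depends continuously on
$v$ and on the extension. Suppose that $u[0]\in\calH$, that $v_j\to u$ on
$\Omega_T$, and that $v_j=u$ on a fixed $\Omega_{T_0}$. Then the extensions
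can be chosen to converge to $u[0]$ in $\calH$: for $r\ge T$, apply to
$u[0]$ a small $r$-dependent rotation, equal to the identity for $r\ge T+1$.

\medskip
Our estimates come from the Bogomolny variables $b_\pm=u_r\mp X/r$, compare
\cite{RS}. Since $DX=-u_3\,du$, equation \eqref{eq:wm} gives
\begin{equation}\label{eq:bog}
D_tu_t=D_rb_\pm+\frac{1\mp u_3}{r}\,b_\pm,\qquad
D_tb_\pm=D_ru_t\pm\frac{u_3}{r}\,u_t.
\end{equation}
Hence $A_\pm=\sqrt r(b_\pm+u_t)$ and $B_\pm=\sqrt r(b_\pm-u_t)$ satisfy
\[
D_qA_\pm=\frac{\pm u_3-\frac12}{2r}B_\pm,\qquad
D_pB_\pm=\frac{\pm u_3-\frac12}{2r}A_\pm .
\]
Define nonnegative functions $\alpha,\beta$ of $(p,q)$ by
\[
\alpha^2=\tfrac12\sum_\pm|A_\pm|^2=4r|u_p|^2+\frac{g^2}r,\qquad
\beta^2=\tfrac12\sum_\pm|B_\pm|^2=4r|u_q|^2+\frac{g^2}r .
\]
Then
\begin{equation}\label{eq:ab}
|\partial_q\alpha|\le\frac\beta r,\qquad
|\partial_p\beta|\le\frac\alpha r,\qquad
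\partial_q\alpha^2=\partial_p\beta^2 .
\end{equation}
So there is a function $m(t,r)=\hat m(p,q)$, unique up to a constant, with
\[
dm=\frac\pi2(\alpha^2dp+\beta^2dq).
\]
It is nondecreasing in $p$ and in $q$, and $m_r=\pi er$. Moreover,
\begin{equation}\label{eq:osc}
2\pi|\partial_pu_3|\le\partial_p\hat m,\qquad
2\pi|\partial_qu_3|\le\partial_q\hat m .
\end{equation}
If $0\le m\le E$, then $\|\alpha(\cdot,q)\|_{L^2}^2\le E$ and
$\|\beta(p,\cdot)\|_{L^2}^2\le E$, and \eqref{eq:ab} implies
\begin{equation}\label{eq:out}
|\beta(p',q)-\beta(p,q)|\less\Big(\frac{E}{p+q}\Big)^{1/2},\qquad p'\ge p .
\end{equation}

The next lemma transports energy along a shell of any length, without loss.
It also holds with $(p,\alpha)$ and $(q,\beta)$ interchanged.

\begin{lemma}\label{lem:shell}
Let $I$ be an interval of length $l$, and let
$G\subset\{p\in I,\ r\ge\theta l\}$ be a union of characteristic rectangles
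containing a common point $(p_0,q_0)$. With all norms and integrals
restricted to $G$, the quantity $\alpha^*=\|\sup_q\alpha\|_{L^2_p}$
satisfies
\begin{align*}
\alpha^*&\less_\theta\|\alpha(\cdot,q_0)\|_{L^2}
+\sqrt l\int\frac{\beta(p_0,q)}{p_0+q}\,dq
\less_\theta\|\alpha(\cdot,q_0)\|_{L^2}+\|\beta(p_0,\cdot)\|_{L^2},\\
\beta(p,q)&\le\beta(p_0,q)+C_\theta\sqrt l\,\alpha^*/r .
\end{align*}
\end{lemma}

\begin{proof}
In $G$ we have $r\asymp_\theta p_0+q$. Let $a(q)$ be the $L^2_p$ norm of the
supremum of $\alpha(p,q')$ over $q'$ between $q_0$ and $q$. Integrating
\eqref{eq:ab} in $p$ gives
$\beta(p,q)\le\beta(p_0,q)+C_\theta\sqrt l\,a(q)/r$. Integrating in $q$ then
gives
\[
a(q)\le a(q_0)+C_\theta\Big|\int_{q_0}^q
\frac{\sqrt l\,\beta(p_0,q')}{p_0+q'}+\frac{l\,a(q')}{(p_0+q')^2}\,dq'\Big|.
\]
Since $\int l(p_0+q)^{-2}dq\le1/\theta$, the claims follow from the Gronwall
and Cauchy--Schwarz inequalities.
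\end{proof}

Finally we recall the Cauchy theory.

\begin{proposition}[\cite{Tao}, \cite{Tat}]\label{prop:cauchy}
Each datum in $\calH$ has a maximal solution $u\in C([0,T_+),\calH)$, with
conserved energy and finite speed of propagation. Smooth data, which are
dense, give smooth solutions. The lifespan is lower semicontinuous, and on
compact time intervals the solution depends continuously on the data. If
$T_+<\infty$, the energy of $u[t]$ in $r\le T_+-t$ has a positive limit as
$t\to T_+$.
\end{proposition}

The cited papers give global regularity and continuous dependence for small
energy. One applies them to the data cut off near the origin, and uses the
one-dimensional theory elsewhere. The latter also extends $u$ to $D_{T_+}$.

\section{The sideways problem}\label{sec:side}

Both $w$ and $W=1/w$ satisfy
\begin{equation}\label{eq:chart}
w_{rr}+\frac{w_r}r-\frac w{r^2}-w_{tt}=F(w):=
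\frac{2\bar w}{1+|w|^2}\Big(w_r^2-w_t^2-\frac{w^2}{r^2}\Big).
\end{equation}
The symmetry $w\mapsto1/w$ exchanges the poles, and we use it freely.

Let $\Gamma$ be a graph $r=\rho(t)\ge0$ with $|\rho'|\le\frac12$. A point
lies \emph{above} $\Gamma$ if both characteristics through it, followed
toward the axis, meet $\Gamma$. We have the following maximum principle.

\begin{lemma}\label{lem:max}
Let $Y_\pm$ be continuous on and above $\Gamma$, and satisfy
\[
(\partial_r\mp\partial_t)Y_\pm=-\frac k{2r}(Y_\pm+\varsigma Y_\mp)+F_\pm,
\]
where $\varsigma\in\{1,-1\}$ and $k(t,r)\ge-k_0(r)$ with $k_0\ge0$. Let
$M(r)$ be the supremum of $|Y_\pm|$ over the points above $\Gamma$ of radius
at most $r$. Then
\[
M(r)\le\sup_{\Gamma,\pm}|Y_\pm|
+\int_0^r\Big(\frac{k_0M}{r'}+\sup_{t,\pm}|F_\pm|\Big)dr' .
\]
\end{lemma}

\begin{proof}
The negative part of $k$ can be moved into $F_\pm$, so assume $k\ge0$. Where
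$|Y_\pm|\ge|Y_\mp|$, the derivative of $|Y_\pm|$ along its characteristic is
at most $|F_\pm|$. Hence neither function can reach a barrier which starts
above $\sup_\Gamma|Y_\pm|$ and grows faster than $\sup|F_\pm|$.
\end{proof}

For a solution of \eqref{eq:chart} put
\[
Y_\pm=w_r+\frac wr\pm w_t,\qquad Y_0=\frac{2w}r,\qquad
|w|_*=\max(|Y_+|,|Y_-|,|Y_0|).
\]
The $Y_\pm$ solve the above system with $k=1$, $\varsigma=-1$ and
$F_\pm=F(w)$. Since $r\partial_rY_0=Y_++Y_--2Y_0$, the barrier argument
covers $Y_0$ as well. Also
$|F(w)-F(\tilde w)|\less r(|w|_*+|\tilde w|_*)^2|w-\tilde w|_*$. A
continuity argument gives:

\begin{lemma}\label{lem:stab}
There is $c>0$ with the following property. If two smooth solutions satisfy
$|w|_*,|\tilde w|_*\le K$ on $\Gamma$, then at points above $\Gamma$ with
$r\le c/K$,
\[
|w|_*\le2K,\qquad |w-\tilde w|_*\le2\sup_\Gamma|w-\tilde w|_* .
\]
\end{lemma}

\begin{proposition}\label{prop:side}
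For each $\sigma\in C^\infty(I,\Compl)$ there is a unique solution
$\calS(\sigma)$ on $\Delta(I)$ which defines a smooth wave map up to the
axis and has $w=\sigma(t)r+O(r^3)$. Locally uniform convergence of the
smooth functions $\sigma_j$ to $\sigma$ implies $C^1_{\rm loc}$ convergence
of the solutions.
\end{proposition}

\begin{proof}
For $w=rv$ the equation is
\[
v_{rr}+\frac3rv_r-v_{tt}
=\frac{2\bar v}{1+r^2|v|^2}\big(2rvv_r+r^2(v_r^2-v_t^2)\big).
\]
It determines a formal series $\sigma+\sum_{j\ge1}v_j(t)r^{2j}$ recursively.
A Borel sum $v^a$ solves it up to an error which is flat at $r=0$. Solve for
$v-v^a$ with zero data at $r=\delta$. Lemma~\ref{lem:max} with $k=3$ applies
to $(\partial_r\pm\partial_t)\partial_t^j(v-v^a)$. It shows that these are
$O(r^N)$ for all $j$ and $N$ on a fixed neighborhood of the axis, uniformly
in $\delta$. Higher $r$-derivatives are given by the equation. Letting
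$\delta\to0$ we obtain a flat correction, and so a smooth wave map near the
axis. The one-dimensional theory extends it to $\Delta(I)$. On the axis
$Y_\pm=Y_0=2\sigma$, so uniqueness and continuity follow from
Lemma~\ref{lem:stab}.
\end{proof}

We call $\sigma$ the \emph{axis data}. We write $\calS^*(f)$ for the
solution with $W=f(t)r+O(r^3)$, which equals $\bS$ on the axis. Next we
compute the field outside a small bubble. In this section and the next,
$\eps=\frac1{20}$.

\begin{proposition}\label{prop:inner}
Let $z$ be smooth and nowhere zero on $|t-t_0|\le\tau$, with
$|\partial_t^jz|\less|z|\tau^{-j}$ for $j\le4$. Suppose that
$\kappa=|z(t_0)|/\tau$ is small. Then at $t=t_0$ and
$r\asymp\kappa^\eps\tau$, the solution $\calS(1/z)$ satisfies
\begin{align*}
W_r+\frac Wr&=\Big(\log\frac r{|z|}-\frac12\Big)\ddot z-\frac{\dot z^2}{2z}
+O\big(\kappa^{\eps/2}|z|\tau^{-2}\big),\\
W_t&=\frac{\dot z}r+O\big(\kappa^{\eps/2}|z|\tau^{-2}\big),\qquad
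|W|_*\less\kappa^{-2\eps}|z|\tau^{-2}.
\end{align*}
\end{proposition}

\begin{proof}
Rescale so that $\tau=1$. Then $|z|\asymp\kappa$, and the first four
derivatives of $h=-\log z$ are bounded. Let $L=|\log\kappa|$ and write
$w=re^{h+\xi}$. The function $\xi$ and its gradient vanish on the axis, and
\eqref{eq:chart} becomes
\begin{equation}\label{eq:xi}
\xi_{rr}+\frac{1+2u_3}r\xi_r-\xi_{tt}
=\ddot h+u_3\big((\dot h+\xi_t)^2-\xi_r^2\big).
\end{equation}
As long as $|\nabla\xi|\le1$, the right-hand side is bounded and
$|w|\asymp r/\kappa$. Thus $k=1+2u_3$ is nonnegative for $r\le c\kappa$, and
is always at least $-1$. Lemma~\ref{lem:max} for $\xi_r\pm\xi_t$ and
Gronwall's inequality give
\[
|\nabla\xi|\less rL,\qquad |\xi|\less r^2L .
\]
By continuity these bounds hold for $r\le c/L$.

Put $R=r/|z|$, $u_3^0=(1-R^2)/(1+R^2)$ and $g_0=2R/(1+R^2)$. Let $\xi^0$ be
the regular solution, vanishing on the axis, of
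\[
\xi^0_{rr}+\frac{1+2u_3^0}r\xi^0_r=\ddot h+u_3^0\dot h^2 .
\]
The integrating factor is $rg_0^2$. Hence
$\xi^0_r=r(G_1(R)\ddot h+G_2(R)\dot h^2)$, where
\begin{align*}
G_1&=\frac1{R^2g_0^2}\int_0^Rg_0^2\,R'dR'
=\log R-\frac12+O(R^{-2}\log R),\\
G_2&=\frac1{R^2g_0^2}\int_0^Ru_3^0g_0^2\,R'dR'
=-\log R+1+O(R^{-2}\log R)
\end{align*}
as $R\to\infty$. These elementary functions and their $R\partial_R$
derivatives are $O(\log(2+R))$. So $|\partial_t^j\xi_r^0|\less rL$ for
$j\le2$. Since $|u_3-u_3^0|\less|\xi|$, the operator on the left of
\eqref{eq:xi}, applied to $\xi-\xi^0$, gives
\[
\xi^0_{tt}+(u_3-u_3^0)\Big(\dot h^2-\frac{2\xi^0_r}r\Big)
+u_3(2\dot h\xi_t+\xi_t^2-\xi_r^2)=O(rL).
\]
A second use of Lemma~\ref{lem:max} yields $|\nabla(\xi-\xi^0)|\less r^2L$.
In particular $|\xi_t|\less r^2L$. The proposition now follows from
\[
W=\frac{ze^{-\xi}}r,\qquad W_r+\frac Wr=-\xi_rW,\qquad
W_t=\Big(\frac{\dot z}z-\xi_t\Big)W,\qquad \ddot z=z(\dot h^2-\ddot h).
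\qedhere
\]
\end{proof}

\section{Hidden bubbles}\label{sec:hidden}

\subsection{The model collapse}
Fix a smooth nonincreasing function $\phi$ which equals $1$ for $t\le-1$,
$e^{1/t}$ for small $t<0$, and $0$ for $t\ge0$. The same flat rate appears
in \cite{Col}. For $0<\delta<1$ let $\phi_\delta=(1-\delta)\phi+\delta$.

\begin{proposition}\label{prop:collapse}
For small $\mu>0$, the solutions $\calS(1/(\mu\phi_\delta))$ converge as
$\delta\to0$ to a solution $\bC_\mu$ on $\{r>0\}$. It equals $Q_{1/\mu}$ for
$p\le-1$, $\calS(1/(\mu\phi))$ for $p<0$, and $\bS$ for $q\le0$. Along the
axis, $m$ jumps up by $4\pi$ at $t=0$. Finally, $\bC_\mu\to\bS$ as
$\mu\to0$.
\end{proposition}

\begin{proof}
We have $|\partial_t^j\phi_\delta|\less\phi_\delta^{1-j/8}$ for $j\le4$. Put
$\tau_\delta=c\phi_\delta^{1/8}$, with $c$ so small that $\phi_\delta$
varies by at most a factor $2$ on $[t-\tau_\delta(t),t+\tau_\delta(t)]$.
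Proposition~\ref{prop:inner} applies at each time with
$\kappa=\mu\phi_\delta/\tau_\delta$. The graph
$\Gamma_\delta=\{r=\kappa^\eps\tau_\delta\}$ has slope $O(\mu^\eps)$ and
rises with $\delta$. On it, $|W_\delta|_*\less(\mu\phi_\delta)^{1/2}$. By
Lemma~\ref{lem:stab}, $|W_\delta|_*\less\mu^{1/2}$ between $\Gamma_\delta$
and $r=1$.

Fix $\gamma$, and compare the solutions for $\delta,\delta'\le\gamma$ on
$\Gamma_\gamma$. At a point $(t,r)\in\Gamma_\gamma$ they depend only on the
axis data within distance $\tau_\gamma(t)$ of $t$. So Lemma~\ref{lem:stab}
gives $|W_\delta|_*\less\phi_\gamma(t)^{1/2}$ there, which is
$O(\gamma^{1/2})$ if $\phi(t)\le4\gamma$. If $\phi(t)\ge4\gamma$, then
$\phi\ge\gamma$ on the relevant interval, where the axis data converge
uniformly. On this part of $\Gamma_\gamma$ the solutions converge in $C^1$,
by Proposition~\ref{prop:side}. Lemma~\ref{lem:stab} now gives
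\[
\limsup_{\delta,\delta'\to0}\ \sup_{r=1}|W_\delta-W_{\delta'}|_*
\less\gamma^{1/2}.
\]
Since $\gamma$ is arbitrary, the data on $r=1$ converge, and hence so do the
solutions. The bound $|W|_*\less\mu^{1/2}$ on $r=1$ gives the last claim.
For $q\le0$ the approximating solution is $Q_{1/(\mu\delta)}$. It tends to
$\bS$, and its energy in any disc tends to $4\pi$. The remaining claims
follow.
\end{proof}

\subsection{The trap}
We write $\la\cdot\ra$ for the average over $\vartheta\in\R/2\pi\Z$.

\begin{proposition}\label{prop:trap}
Let $I$ be an open interval, and let $Z(t,\vartheta)$ be smooth and nowhere
zero on $I\times\R/2\pi\Z$. Put
\[
z_\omega(t)=\omega^{-2}Z(t,\omega t),\qquad
f(t)=\frac14\big\la|Z_\vartheta|^2/\bar Z\big\ra .
\]
Then $\calS(1/z_\omega)\to\calS^*(f)$ on $\Delta(I)$ as $\omega\to\infty$.
\end{proposition}

\begin{proof}
All estimates are locally uniform in $t\in I$. Let $\Psi=W_r+W/r$,
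$r_1=\omega^{-1-\eps}$ and $r_2=\omega^{-1/2}$.

\smallskip
{\bf Step 1:} \emph{The field at $r_1$.} Proposition~\ref{prop:inner}
applies with $\tau=1/\omega$ and $\kappa\asymp1/\omega$. At $r=r_1$ it gives
$|W|_*\less\omega^{2\eps}$ and
$(\Psi,W_t)=(\Phi_0,\Theta_0)(t,\omega t)+o(1)$, where
\[
\Phi_0=\Big(\log\frac{\omega^{1-\eps}}{|Z|}-\frac12\Big)
Z_{\vartheta\vartheta}-\frac{Z_\vartheta^2}{2Z},\qquad
\Theta_0=\omega^\eps Z_\vartheta .
\]
An integration by parts shows that
\[
-\la Z_{\vartheta\vartheta}\log|Z|\ra
=\tfrac12\la Z_\vartheta^2/Z\ra+\tfrac12\la|Z_\vartheta|^2/\bar Z\ra .
\]
Therefore $\la\Phi_0\ra=2f$ and $\la\Theta_0\ra=0$.

\smallskip
{\bf Step 2:} \emph{Linear propagation to $r_2$.} With $t$ as a parameter,
solve
\[
\Phi_\rho=\Theta_\vartheta,\qquad
\Theta_\rho+\Theta/\rho=\Phi_\vartheta
\]
for $\rho\ge\omega r_1$, with data $(\Phi_0,\Theta_0)$. By
Lemma~\ref{lem:max}, the derivatives of $\Phi$ and $\Theta$ in the parameter
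are $O(\omega^\eps)$. The averages remain $(2f,0)$. For the $j$-th Fourier
coefficients, $j\ne0$, the sum $|\Phi_j|^2+|\Theta_j|^2$ is nonincreasing in
$\rho$ and is initially $O(\omega^{2\eps}j^{-4})$. Moreover, $\Phi_j$ solves
Bessel's equation of order zero in the variable $|j|\rho$, and
$\Theta_j=\partial_\rho\Phi_j/(ij)$. So for $\rho\ge1$ this sum is at most
$C/\rho$ times its value at $\rho=1$. Thus
\[
|\Phi-2f|+|\Theta|\less\omega^\eps\rho^{-1/2}.
\]
The true solution satisfies $\Psi_r=\partial_tW_t+F(W)$ and
$\partial_rW_t+W_t/r=\Psi_t$. On $[r_1,r_2]$ we have
$|F(W)|\less r\omega^{6\eps}$, by Lemma~\ref{lem:stab}. Applying
Lemma~\ref{lem:max} to the difference, we find there
\[
\big|(\Psi,W_t)-(\Phi,\Theta)(t,\omega t,\omega r)\big|
\less o(1)+\omega^{6\eps}r_2^2+\omega^\eps r_2=o(1).
\]

\smallskip
{\bf Step 3:} \emph{Comparison with $\calS^*(f)$.} At $r=r_2$ we have shown
that $\Psi\pm W_t\to2f$. Integrating $(rW)_r=r\Psi$ from $r_1$, where
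$rW=O(\omega^{-2})$, gives $2W/r\to2f$ as well. The three quantities have
the same limit for $\calS^*(f)$. By Lemma~\ref{lem:stab}, the solutions
converge in $C^1$ at each small fixed radius, and hence on $\Delta(I)$.
\end{proof}

\subsection{Relaxed solutions}
A \emph{copy} of $\bC_\mu$ is its image under a time translation, a scaling
and a map $w\mapsto cw^{\pm1}$ with $|c|=1$.

\begin{defi}
a) A solution is \emph{relaxed} over a time interval $I$ if it is a smooth
wave map near each point $(t,0)$, $t\in I$, with finitely many exceptions of
the following kind. Each exceptional time is the center of a closed interval
$J$ in the interior of $I$, and these \emph{exceptional intervals} are
disjoint. On $\Delta(J)$ the solution is a copy of some
$\bC_\mu|_{\Delta([-2,2])}$, or the time reverse of one. We speak of a
\emph{collapse} and an \emph{emergence}, respectively.

b) The \emph{level} $n(t)$ is the number of collapses before $t$ minus the
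number of emergences before $t$. A \emph{state} is a solution on some $D_T$
which is relaxed over $[0,T)$, has data in $\calH$, and satisfies $n\ge0$.
\end{defi}

The level counts hidden bubbles. By uniqueness and
Proposition~\ref{prop:cauchy}, a state on $D_T$ without exceptional times is
the ordinary solution of its Cauchy problem, and $T_+\ge T$. We say that
states \emph{converge} if they converge as solutions and their data converge
in $\calH$.

\begin{theorem}\label{thm:relax}
Let $u$ be a state on $D_T$, and let $T'<T$. Then on $D_{T'}$, $u$ is a
limit of states without exceptional times.
\end{theorem}

\begin{proof}
We induct on the number of exceptional times, and may assume that $T'$
follows all the exceptional intervals. Let $t_-$ be a collapse after which
the level is maximal. The next exceptional time $t_+$ is then an emergence.
If there is none, put $t_+=T$ and omit the conditions at $t_+$ below. We may
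assume that $u=\bN$ on the axis just before $t_-$. On the outer halves of
the two exceptional intervals the axis data are $1/z$, with
\[
z=c_-\phi\Big(\frac{t-t_-}{l_-}\Big),\qquad\text{respectively}\qquad
z=c_+\phi\Big(\frac{t_+-t}{l_+}\Big),
\]
for some $l_\pm>0$ and $c_\pm\in\Compl\setminus\{0\}$. Over $(t_-,t_+)$ we
have $u=\calS^*(f)$, where $f$ is smooth and vanishes near $t_\pm$.

The range of $f$ has measure zero in $\Compl$. So there are arbitrarily
small $\gamma\in\Compl$ for which $f+\gamma$ has no zeros. Let $0\le\chi\le1$
be a smooth cutoff which equals $1$ on the support of $f$ and vanishes near
$t_\pm$. Since $\Compl\setminus\{0\}$ is connected, there is a smooth,
nowhere vanishing $\zeta(t)$ which equals $8(f+\gamma)$ on the support of
$\chi$ and equals $c_\pm$ near $t_\pm$. Set
\[
Z=\zeta(t)\Big(1+\frac12\chi(t)\cos\vartheta\Big)^2 .
\]
Then $|Z_\vartheta|^2/\bar Z=\zeta\chi^2\sin^2\vartheta$, and therefore
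$\frac14\la|Z_\vartheta|^2/\bar Z\ra=f+\gamma\chi^2$.

Let $z=\omega^{-2}Z(t,\omega t)$ on $(t_-,t_+)$, and replace $\phi$ by
$\phi_\delta$ with $\delta=\omega^{-2}$ on the two outer half-intervals. The
resulting $z$ is smooth and nowhere zero, and it is unchanged near the two
ends. Splice $\calS(1/z)$ with the earlier and later parts of $u$. This
removes the exceptional times $t_\pm$ and keeps the level nonnegative.

By Propositions~\ref{prop:collapse} and~\ref{prop:trap} and the continuity
of splicing, the new solution converges as $\omega\to\infty$. Its limit is
obtained from $u$ by replacing $f$ with $f+\gamma\chi^2$, and this tends to
$u$ as $\gamma\to0$. After completion we have states with fewer exceptional
times which converge to $u$.
\end{proof}

\section{The energy inside the light cone}\label{sec:cone}

Let $u$ be a state on $D_T$, and let $s<T$ follow its exceptional intervals.
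Solving the Cauchy problem from $u[s]$ extends $u$ to $D_{T_+}$, where now
$T_+\ge T$ is the end of the lifespan of that solution. We call this the
\emph{free continuation} of $u$ from time $s$. Ordinary solutions with
arbitrary data in $\calH$ are included, as the case $s=0$, $n=0$.

\begin{lemma}\label{lem:smooth}
For $s<T'<T_+$, a free continuation is a limit of states on $D_{T'}$ which
agree with it up to $s$ and have the same exceptional times.
\end{lemma}

\begin{proof}
Approximate $u[s]$ by smooth data and use Proposition~\ref{prop:cauchy}. If
$s>0$, leave the data unchanged near $r=0$, where they are already smooth.
Then splice the solutions on $\Delta([s,T'])$ with $u$, and complete.
\end{proof}

For a state or a free continuation we normalize $m(0,0)=0$. By
Proposition~\ref{prop:collapse} and monotonicity,
\[
m(t,0)=4\pi n(t),\qquad 0\le m\le E,
\]
where $E$ is the energy of the data. The energy not yet radiated at retarded
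time $s$, hidden bubbles included, is
\[
\calM(s)=\lim_{p\to\infty}\hat m(p,-s)\ge4\pi n(s).
\]
It is nonincreasing, since for $s<s'$
\begin{equation}\label{eq:loss}
\calM(s)-\calM(s')
=\lim_{p\to\infty}\frac\pi2\int_{-s'}^{-s}\beta^2(p,q)\,dq .
\end{equation}
A free continuation with final level $n$ \emph{disperses} if $T_+=\infty$
and $\calM(\infty)=4\pi n$.

\begin{lemma}\label{lem:bondi}
a) For fixed $s<T$, $\calM(s)$ is continuous under convergence of states, or
of free continuations, on $D_T$.

b) For data in $\calH_d$, we have $u\to(-1)^d\bN$ uniformly on $r\ge t-s$ as
$t\to\infty$.

c) If a free continuation with data in $\calH_d$ disperses, then
$n\equiv d\pmod 2$.
\end{lemma}

\begin{proof}
Write $\hat m(p,-s)=\hat m(p,K)-\frac\pi2\int_{-s}^K\beta^2dq$ and use
\eqref{eq:out}. For $P\ge K>s$ this gives
\[
0\le\calM(s)-\hat m(P,-s)\le E-\hat m(K,K)
+CE\Big(\frac{K+s}{P-s}\Big)^{1/2}.
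\]
Here $E-\hat m(K,K)$ is the initial energy in $r\ge K$. The right-hand side
is thus uniformly small along a convergent sequence, if $K$ and then $P$ are
large. As $\hat m(P,-s)$ converges, a) follows.

By \eqref{eq:osc}, $u$ is close to $(-1)^d\bN$ in $p,q\ge K$ when $K$ is
large. For fixed $p$, its oscillation over $-s\le q\le K$ is $O(p^{-1/2})$.
This proves b). In c), $u_3$ varies by less than $1$ on the line $q=-s$ for
large $s$, again by \eqref{eq:osc}. It starts at $(-1)^n$ and tends to
$(-1)^d$.
\end{proof}

We shall need a local energy estimate at the axis.

\begin{lemma}\label{lem:led}
There is $e_*>0$ such that a solution as in Proposition~\ref{prop:cauchy}
or~\ref{prop:side}, defined over $[-1,1]$ and with energy at most $e_*$ in
$r\le1$ at $t=0$, satisfies
\[
\int_{-1/2}^{1/2}\int_0^{1/4}r^{1/4}e\,dr\,dt\le C .
\]
\end{lemma}

\begin{proof}
By approximation and symmetry we may take $u$ smooth and equal to $\bN$ on
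the axis. By \eqref{eq:osc}, $1-u_3\le e_*$ on $\Delta([-1,1])$. From
\eqref{eq:bog},
\[
\tfrac12\partial_r(|u_t|^2+|b_\pm|^2)-\partial_t(u_t\cdot b_\pm)
=-\frac1r\big(\pm u_3|u_t|^2+(1\mp u_3)|b_\pm|^2\big).
\]
Multiply by $r^{5/4}\chi(r)$, where $\chi$ is nonincreasing, equals $1$ on
$[0,\frac14]$ and vanishes beyond $\frac12$. Integrate over $|t|\le\frac12$,
and add three times the $+$ identity to the $-$ identity. The result is
\[
\iint r^{1/4}\chi\Big(\frac12|u_t|^2+\frac12|b_+|^2
+\frac{11}8(|b_+|^2-|b_-|^2)+O(e_*e)\Big)dr\,dt=O(e_*).
\]
Now $|b_+|^2-|b_-|^2=\frac4r\partial_r(1-u_3)$ and $1-u_3\ge g^2/2$. An
integration by parts gives
\[
\int r^{1/4}\chi(|b_+|^2-|b_-|^2)\,dr
\ge\frac32\int r^{1/4}\chi\frac{g^2}{r^2}\,dr .
\]
So the main terms control $\iint r^{1/4}\chi e$, and they absorb the error.
\end{proof}

The next result is the form we need of Struwe's bubbling theorem \cite{Str}.
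Its first step goes back to \cite{CT}, \cite{ShT}. We give the proof because
our maps are neither smooth nor co-rotational.

\begin{proposition}\label{prop:bubble}
Let $u$ be a free continuation from time $s$ which does not disperse, say
with $u(s,0)=\bN$. Then there are $\sigma\ne0$, times $t_j\to T_+$ and
scales $\lambda_j=o(\min(t_j-s,T_+-t_j))$ such that
\[
u(t_j+\lambda_jt,\lambda_jr)\to Q_\sigma ,
\]
and the energy of $u[t_j]$ in $r\le\lambda_j$ is at most $e_*/2$.
\end{proposition}

\begin{proof}
After translating time and subtracting a constant from $m$, we have $s=n=0$.

\smallskip
{\bf Step 1:} \emph{No energy at the self-similar scale.} If $T_+<\infty$,
let $J_h=[T_+-2h,T_+-h]$ with $h\to0$, and let
$m_0=\lim_{t\to T_+}m(t,T_+-t)$. Otherwise let $J_h=[h,2h]$ with
$h\to\infty$, and let $m_0=\calM(\infty)$. In both cases $m_0>0$. We claim
that
\begin{equation}\label{eq:ss}
\sup_{t\in J_h}|m(t,\theta h)-m_0|\to0\qquad\text{for each }0<\theta<1 .
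\end{equation}
In the first case apply Lemma~\ref{lem:shell} to
$\{T_+-2h\le p\le T_+,\ q\le0,\ r\ge\theta h\}$, with $(p_0,q_0)=(T_+,0)$.
Both terms in the first bound for $\alpha^*$ tend to zero, because
$\alpha(\cdot,0)$ and $\beta(T_+,\cdot)$ are fixed $L^2$ functions. Together
with the bound for $\beta$, this shows that the energy in
$\theta h\le r\le T_+-t$ tends to zero.

In the second case fix $s'>0$. Apply the lemma, with $p$ and $q$
interchanged, to $\{-2h\le q\le-s',\ p\le p_0,\ r\ge\theta h\}$ with
$q_0=-s'$, and let $p_0\to\infty$. By \eqref{eq:loss}, the energy in
$\theta h\le r\le t-s'$ is at most $C_\theta(\calM(s')-m_0)+o(1)$. Since
$m(t,t-s')\to\calM(s')$, letting $s'\to\infty$ gives \eqref{eq:ss}.

\smallskip
{\bf Step 2:} \emph{Choice of times.} Integrate the virial identity
\[
\partial_t(r^2u_t\cdot u_r)
=\tfrac12\partial_r\big(r^2|u_t|^2+r^2|u_r|^2-g^2\big)-r|u_t|^2
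\]
over $J_h$ against $\chi(r/h)$, with $\chi$ as in the last proof. By
\eqref{eq:ss}, the cutoff terms and the boundary terms are $o(h)$. Hence
$\int_{J_h}\int_0^{h/4}|u_t|^2r\,dr\,dt=o(h)$. By the Hardy--Littlewood
maximal inequality, there are times $t_j$ in the middle thirds of intervals
$J_{h_j}$ at which the maximal function of
$1_{J_{h_j}}\int_0^{h_j/4}|u_t|^2r\,dr$ tends to zero. Define $\lambda_j$ by
$m(t_j,\lambda_j)=e_0:=\frac12\min(m_0,e_*)$. Then $\lambda_j=o(h_j)$ by
\eqref{eq:ss}, and the rescaled solutions $v_j$ satisfy $\partial_tv_j\to0$
in $L^2_{\rm loc}$.

\smallskip
{\bf Step 3:} \emph{The limit.} By Lemma~\ref{lem:shell} and
\eqref{eq:null}, $\partial_p\partial_qv_j$ is bounded in $L^2_{\rm loc}$. So
$\partial_pv_j$ is $L^2$-equicontinuous in $q$, and $\partial_qv_j$ is
$L^2$-equicontinuous in $p$. Their difference tends to zero, so both are
precompact in $L^2_{\rm loc}$. A subsequence then converges in
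$H^1_{\rm loc}$ on almost every characteristic, and therefore as a sequence
of solutions.

The limit is static and has finite energy. By \eqref{eq:bog},
$r^2|b_+||b_-|$ is constant, hence zero, and one of $b_\pm$ vanishes
identically. Since $u_3>0$ for $r\le1$, the limit is some $Q_\sigma$. For
$|t|\le\frac12$ the energy of $v_j$ in $r\le2$ is at least $e_0$. By
Lemma~\ref{lem:led}, the part in $r\le\rho$ has time average
$O(\rho^{3/4})$. Hence $\sigma\ne0$.
\end{proof}

\section{Capture and annihilation}\label{sec:capture}

\subsection{Changing the axis data}
Convergence to $Q_\sigma$ gives no pointwise control of the axis data. We
show that at a well chosen time they can nevertheless be switched to the
constant $\sigma$.

\begin{lemma}\label{lem:cut}
Let $\sigma\in\Compl$ and $1\le a_j\to a\le\infty$. Let $\sigma_j$ be smooth
on $[-a_j,1]$. Suppose that $\calS(\sigma_j)\to Q_\sigma$, and that
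$\calS(\sigma_j)$ has energy at most $e_*$ in $r\le1$ at $t=0$. Then there
are smooth $\tilde\sigma_j$, equal to $\sigma_j$ for $t\le-\frac12$ and to
$\sigma$ for $t\ge\frac12$, such that $\calS(\tilde\sigma_j)\to Q_\sigma$ on
$\Delta((-a,\infty))$.
\end{lemma}

\begin{proof}
{\bf Step 1:} \emph{The time of the switch.} By Lemma~\ref{lem:led} and
Fubini's theorem, there is $p_j\in[-\frac18,\frac18]$ with
\begin{equation}\label{eq:line}
\int_{p=p_j,\ r\le1/4}r^{1/4}e\,dr\le C .
\end{equation}
Translate time so that $p_j=0$, and put $y=\sqrt r\,(w-\sigma r)$. By
Cauchy--Schwarz, the integral of $|y_q|$ over $\{p=0,\ r\le R\}$ is
$O(R^{7/8})$. Away from the axis, $y_q\to0$ in $L^2$ on this line. So there
are positive $\eps_j\to0$ with
\begin{equation}\label{eq:data}
\int_{p=0,\ r\le R}|y_q|\,dq\le\eps_jR^{4/5},\qquad R\le\tfrac14 .
\end{equation}
Let $\tilde\sigma_j$ pass from $\sigma_j$ to $\sigma$ by a smooth convex
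interpolation on $[0,\delta]$, where $\delta=\delta_j\to0$ is chosen below.
From now on $w$ and $y$ refer to $\calS(\tilde\sigma_j)$. This solution is
unchanged for $p\le0$, and it equals $Q_\sigma$ for $q\le-\delta$. It
remains to study $G=\{p\ge0,\ q\ge-\delta,\ r>0\}$.

\smallskip
{\bf Step 2:} \emph{An $L^1$ estimate.} Let $G_R=G\cap\{r\le R\}$ and
\[
\calV(R)=\int_{p=0,\ r\le R}|y_q|\,dq+\iint_{G_R}|y_{pq}|\,dp\,dq .
\]
The function $y$ and its gradient vanish on the axis and on $q=-\delta$.
With suprema taken in $G_R$, it follows that each of $\sup|y|$,
$\int\sup_q|y_p|\,dp$ and $\int\sup_p|y_q|\,dq$ is at most $\calV(R)$. By
\eqref{eq:chart},
\[
y_{pq}=\frac{3y}{16r^2}+\frac{\sqrt r}4F(w).
\]
Lemma~\ref{lem:stab} bounds $|w|_*$ near the axis by a constant $C_j$
independent of $\delta$. Hence
$\iint_{G_{100\delta}}|y_{pq}|\le C_j\delta^{3/2}$, which is at most
$\eps_j\delta^{4/5}$ if $\delta$ is small enough.

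Put $M=100\eps_j$. Suppose that $R\ge100\delta$ and that
$\calV(r)\le Mr^{4/5}$ for $50\delta\le r\le R$. At radius $r$ the set $G$
has width $2r+\delta$ in $t$, and $dp\,dq=2\,dt\,dr$. So over
$100\delta\le r\le R$ the linear term contributes at most
\[
\frac34\int_{100\delta}^R\Big(1+\frac\delta{2r}\Big)\calV(r)\frac{dr}r
\le\frac{15}{16}\cdot\frac{201}{200}MR^{4/5}\le0.95\,MR^{4/5}.
\]
For the nonlinear term write $v=w-\sigma r$. Since $F(\sigma r)=0$,
\[
|F(w)|\less|w|\Big(|\sigma|\Big(|v_p|+|v_q|+\frac{|v|}r\Big)
+|v_p||v_q|+\frac{|v|^2}{r^2}\Big).
\]
On a dyadic block $\rho/2\le r\le\rho$, the integral of $\sqrt r|F|$ is
therefore at most $C(|\sigma|\rho+\rho^{-1/2}\calV(\rho))^2\calV(\rho)$.
Summing, and using \eqref{eq:data}, we obtain
\[
\calV(R)\le\big(0.02+0.95+C(|\sigma|R+MR^{3/10})^2\big)MR^{4/5}.
\]
By continuity, there is $r_0>0$, depending only on $\sigma$, such that for
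large $j$
\begin{equation}\label{eq:V}
\calV(R)\le100\eps_jR^{4/5},\qquad 50\delta\le R\le r_0 .
\end{equation}

\smallskip
{\bf Step 3:} \emph{Convergence.} Fix $R\le r_0$. On $G\cap\{r=R\}$,
\eqref{eq:V} shows that $y\to0$ uniformly and $\nabla y\to0$ in $L^1$. It
also shows that $\int\beta\,dq$ and $\int\alpha\,dp$ are $O(\rho^{4/5})$
along any characteristic in a block $r\asymp\rho\ge100\delta$. For
$r\le100\delta$ we have $\alpha+\beta\le C_j\sqrt r$. If $\delta$ is small
enough, integration of \eqref{eq:ab} from the boundary of $G$ gives
\[
\alpha\less(p+\delta)^{-1/5},\qquad
\beta\less1_{q>0}\,\beta(0,q)+(|q|+\delta)^{-1/5}\qquad\text{in }G_{r_0}.
\]
The squares of the right-hand sides are uniformly integrable. For
$\beta(0,q)$ this follows from \eqref{eq:line} and from convergence away
from the axis. Hence $\nabla y\to0$ in $L^2$ on $G\cap\{r=R\}$. So the data
on the whole line $r=R$ converge locally to those of $Q_\sigma$. Since $R$
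is arbitrarily small, the lemma follows.
\end{proof}

Next we estimate the effect on the Cauchy data of a change made at a small
scale. For a solution $V$ on $\{0\le p\le l\}$, let
\[
\calI(V)=\limsup_{q\to\infty}\|\alpha(\cdot,q)\|_{L^2(0,l)}
\]
be the size of its incoming radiation. This quantity is scale invariant.

\begin{lemma}\label{lem:graft}
Let $u_j$ be states with $u_j[0]\to u[0]$ in $\calH$, and let
$\rho_j/t_j\to0$. Let $v_j$ be solutions on $\Omega_{t_j+l\rho_j}$ which
equal $u_j$ on $\Omega_{t_j}$. Suppose that
$v_j(t_j+\rho_jt,\rho_jr)\to V$ on $\{0\le p\le l\}$. Then the $v_j[0]$ have
extensions in $\calH$ with
\[
\limsup_{j\to\infty}\ {\rm dist}(v_j[0],u[0])\le C\,\calI(V),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $I_j=[t_j,t_j+l\rho_j]$ and $K\ge2l$. Apply Lemma~\ref{lem:shell} to
$v_j$ on $\{p\in I_j,\ q\ge q_0\}$, with $(p_0,q_0)=(t_j,K\rho_j-t_j)$ and
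$\theta=1$. On the line $p=t_j$ we have $v_j=u_j$. Therefore
\[
\limsup_j\alpha^*\less\|\alpha_V(\cdot,K)\|_{L^2(0,l)}+(lE/K)^{1/2}.
\]
The energy of $u_j[0]$ on $I_j$ tends to zero, because $|I_j|/t_j\to0$. By
the monotonicity of $m$, so does $\|\beta(t_j,\cdot)\|_{L^2(I_j)}$. The last
estimate of Lemma~\ref{lem:shell} then shows that $\beta\to0$ in $L^2$ on
$\{t=0,\ r\in I_j\}$. Letting $K\to\infty$, the sum $E_j$ of the energies of
$u_j[0]$ and $v_j[0]$ on $I_j$ satisfies $\limsup E_j\less\calI(V)^2$.

At the right end of $I_j$ we have $|v_j-u_j|\less(E_j|I_j|/t_j)^{1/2}$.
Extend $v_j[0]$ by applying to $u_j[0]$ a rotation of this size, which
returns to the identity at constant speed over the next interval of length
$|I_j|$. The energy on that interval is $O(E_j)+o(1)$. Outside the two
intervals, $v_j[0]=u_j[0]$.
\end{proof}

\subsection{Capturing a bubble}

\begin{proposition}\label{prop:capture}
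Let $u$ be a free continuation from time $s$ which does not disperse. Then
there are states, with data arbitrarily close to $u[0]$, which agree with
$u$ up to $s$ and have exactly one more exceptional time, a collapse.
\end{proposition}

\begin{proof}
Take $t_j$, $\lambda_j$ and $\sigma$ from Proposition~\ref{prop:bubble}, and
use the rescaled coordinates defined there. By Lemma~\ref{lem:smooth} there
are states $u_j$, with $u_j[0]\to u[0]$, whose rescalings satisfy the
hypotheses of Lemma~\ref{lem:cut} with $a=\infty$. Splice $u_j$ with the
solution given by that lemma. The rescaled axis data then equal $\sigma$ for
$t\ge\frac12$.

Let $V$ be the copy of $\bC_\mu$ which starts as $Q_\sigma$ and whose
exceptional interval begins at $t=1$. Splice with $V$, continuing to the
time which corresponds to $t=3$ for $\bC_\mu$. The resulting solutions equal
$u_j$ on $\Omega_{t_j-\lambda_j}$, and their rescalings converge to $V$. By
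Lemma~\ref{lem:graft} they can be completed to states. For small $\mu$, the
distance of their data from $u[0]$ is at most
\[
C\limsup_{q\to\infty}\|\alpha_{\bC_\mu}(\cdot,q)\|_{L^2(-3,3)}+o(1).
\]
By Lemma~\ref{lem:shell}, the first term is bounded by a multiple of
\[
\|\alpha_{\bC_\mu}(\cdot,15)\|_{L^2(-3,3)}
+\|\beta_{\bC_\mu}(-3,\cdot)\|_{L^2(15,\infty)} .
\]
This tends to zero with $\mu$, because $\bC_\mu\to\bS$ and
$\bC_\mu=Q_{1/\mu}$ on $p=-3$.
\end{proof}

Since $4\pi n\le E$, the proposition can be applied only finitely many times
within a set of bounded energy. We conclude:

\begin{cor}\label{cor:all}
Let $u$ be a free continuation from time $s$, and let $\calO\subset\calH$ be
an open set containing $u[0]$. Then there is a state with data in $\calO$
which agrees with $u$ up to $s$, has no new emergences, and whose free
continuation disperses.
\end{cor}

\subsection{Annihilating two bubbles}
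We use the following consequence of \cite[Theorems 1.6 and 1.7]{Rod}:
\emph{there is a co-rotational solution of degree zero and energy $8\pi$
which scatters as $t\to-\infty$ and blows up in finite forward time.}

\begin{lemma}\label{lem:model}
For each small $\eta>0$ there is a solution $\bA$ on $\{p\le3\}$, relaxed
over $(-\infty,3)$, with the following properties.

(i) It equals $\bN$ for $p\le\frac12$, and its exceptional times are two
emergences.

(ii) With $l=3$, one has $\calI(\bA)\le C\sqrt\eta$.

(iii) There is a compact interval $J\subset(-3,0)$ with
$|J|\le\eta(3+\min J)$ and $\frac\pi2\int_J\beta^2(3,q)\,dq>7\pi$.
\end{lemma}

\begin{proof}
{\bf Step 1:} \emph{Two collapses.} Start with the solution of \cite{Rod}.
The energy of a free wave concentrates near the light cone \cite{CL}. So
there is an interval $I=[p_1,p_2]$ such that, for all very negative $t$, the
energy in $\{p\in I\}$ exceeds $\frac{15}2\pi$. Since $\hat m(p_2,\cdot)$ is
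bounded and monotone, it follows that
$\hat m(p_2,q)-\hat m(p_1,q)>7\pi$ for all large $q$. After a large time
translation, which also translates $I$, we have
\begin{equation}\label{eq:flux}
\frac\pi2\int_I\alpha^2(p,0)\,dp>7\pi,\qquad |I|\le\eta\min I .
\end{equation}
This is an open condition on the Cauchy data, which determine the solution
in $q\ge0$. By Proposition~\ref{prop:capture} and Corollary~\ref{cor:all},
there is a state satisfying \eqref{eq:flux}, with data in $\calH_0$ and
$E<8\pi+\eta$, which has at least one collapse and no emergence, and whose
free continuation disperses. By Lemma~\ref{lem:bondi} c) and the bound
$4\pi n\le E$, it has exactly two collapses.

\smallskip
{\bf Step 2:} \emph{A constant future.} Let $L\to\infty$. Approximate this
continuation on $D_{4L}$ by states $u_L$, as in Lemma~\ref{lem:smooth}, and
consider $u_L(Lt,Lr)$. Since the continuation disperses, we can arrange that
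$m-8\pi\to0$ uniformly on $\Delta([1,3])$. So these solutions converge to
$Q_0=\bN$ there. Apply Lemma~\ref{lem:cut}, centered at $t=2$ and with
$a=1$, and splice. We get relaxed solutions $B_L$ on $\Delta([0,\infty))$
which are unchanged for $p\le\frac32$, equal $\bN$ for $q\le-\frac52$, and
converge to $\bN$ on $\Delta((1,\infty))$.

On the segment $p=\frac32$, $-\frac54\le q\le0$ we have
$8\pi\le m<8\pi+\eta$, so $\|\beta\|_{L^2}^2\le\eta$ there. Apply
Lemma~\ref{lem:shell}, with $p$ and $q$ interchanged, to
$[\frac32,4]\times[-\frac54,0]$ with base point $(\frac32,-\frac54)$.
Together with the convergence for $q\le-\frac54$, this gives
$\|\beta(4,\cdot)\|_{L^2(-3,0)}\less\sqrt\eta$ for large $L$. Apply it again
to $[4,\infty)\times[-3,0]$ with base point $(4,-3)$. Since
$\alpha(\cdot,-3)=0$, the same bound holds for all $p\ge4$.

\smallskip
{\bf Step 3:} \emph{Time reversal.} Fix a large $L$ and put
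$\bA(t,r)=B_L(3-t,r)$. Then (i) and (ii) follow from Step 2, and (iii) is
\eqref{eq:flux} with $J=L^{-1}I-3$.
\end{proof}

\begin{proposition}\label{prop:kill}
Let $u$ be a state on $D_T$ with final level at least $2$, and let $s<T$.
Then there are states, with data arbitrarily close to $u[0]$, which agree
with $u$ up to $s$ and satisfy $\calM(s')\le\calM(s)-6\pi$ at some later
time $s'$.
\end{proposition}

\begin{proof}
Choose $t_*\in(s,T)$ after the exceptional intervals. We may assume that
$u(t_*,0)=\bN$. Multiply the axis data by a cutoff which equals $1$ for
$t\le t_*$ and vanishes for $t\ge t_*+\rho/4$. By (i), the resulting
solution can be spliced with $\bA((t-t_*)/\rho,r/\rho)$, and the level stays
nonnegative. After rescaling by $\rho$, the axis data on $t\le\frac12$ tend
to zero locally uniformly as $\rho\to0$. So the rescaled solutions converge
to $\bA$. By (ii) and Lemma~\ref{lem:graft}, for small $\rho$ we obtain a
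state on $D_{t_*+3\rho}$ whose data lie within $C\sqrt\eta$ of $u[0]$.

Write $\rho J-t_*=[-s',-s'']$, so that $s<s''<s'<t_*+3\rho$. By (iii),
\eqref{eq:out} and \eqref{eq:loss},
\[
\calM(s'')-\calM(s')\ge7\pi-CE\sqrt\eta .
\]
It remains to take $\eta$ small.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Fix $d\in\{0,1\}$. For $j\ge1$ let $\calG_j$ be the set of data in $\calH_d$
whose ordinary solution satisfies
\[
\calM(s)<4\pi d+1/j\qquad\text{for some } s\in(j,T_+).
\]
This set is open, by Proposition~\ref{prop:cauchy} and
Lemma~\ref{lem:bondi} a).

\smallskip
{\bf Step 1:} \emph{The sets $\calG_j$ are dense.} Let $\calO\subset\calH_d$
be open and nonempty. Smooth data give states, so we may define $m_*\ge0$ as
the infimum of $\calM(s)$ over all states on some $D_T$ with data in
$\calO$, and all $0<s<T$. Choose such a state $u$ and a time $s_0$ with
$\calM(s_0)<m_*+1$. Let $s\in(s_0,T)$ follow its exceptional intervals. By
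the continuity of completion and Lemma~\ref{lem:bondi} a), $u[0]$ has an
open neighborhood $\calO'\subset\calO$ with the following property: every
state with data in $\calO'$ which agrees with $u$ up to $s$ satisfies
$\calM(s_0)<m_*+1$.

By Corollary~\ref{cor:all}, one of these states has a dispersing free
continuation. Let $n$ be its final level. If $n\ge2$, then
Proposition~\ref{prop:kill} produces a state with data in $\calO'$ and
$\calM(s')<m_*+1-6\pi$, contrary to the definition of $m_*$. So $n\le1$, and
$n=d$ by Lemma~\ref{lem:bondi} c). The continuation therefore satisfies
$\calM(s_1)<4\pi d+1/j$ for some $s_1>j$. By Lemma~\ref{lem:smooth} and
Theorem~\ref{thm:relax}, on $D_{s_1+1}$ it is a limit of states without
exceptional times. These are ordinary solutions. By Lemma~\ref{lem:bondi}
a), their data eventually lie in $\calO\cap\calG_j$.

\smallskip
{\bf Step 2:} \emph{The radiation.} We claim that for every ordinary
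solution with $T_+=\infty$ there is a free wave $\varphi$ such that
\begin{equation}\label{eq:rad}
\lim_{t\to\infty}\int_{|x|>t-s}|\nabla_{t,x}(U-\varphi)|^2dx=0
\qquad\text{for every }s .
\end{equation}
By \eqref{eq:null}, the first two components of $\partial_p(\sqrt r\,u_q)$
are $O(\alpha^2\beta+\alpha/r)$. For almost every $q$ this is integrable at
$p=\infty$, by \eqref{eq:out}. The third component of $\sqrt r\,u_q$ is
$O(g\beta)$, which tends to zero by Lemma~\ref{lem:bondi} b). Hence
$\sqrt r\,u_q$ has a limit $\Lambda(q)$ as $p\to\infty$, with
$\Lambda\in L^2(\R)$. By \eqref{eq:out} and dominated convergence, the
convergence holds in $L^2(-s\le q\le K)$ on the slices $t={\rm const}$. On
these segments $\alpha\to0$ in $L^2$, since \eqref{eq:ab} gives
$\alpha(p,q)\le\alpha(p,K)+O(1/r)$. The energy in $q\ge K$ is uniformly
small for large $K$.

Now let $\Lambda(q,\theta)$ be $\Lambda(q)$ rotated through $\theta$. Every
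function in $L^2(\R\times S^1)$ is a radiation field, see \cite{CL} and
\cite[Theorem 2.6]{LSW}. That is, there is a finite energy free wave with
\[
\sqrt r\,(\varphi_t,\varphi_r,r^{-1}\varphi_\theta)
-(-\Lambda,\Lambda,0)(r-t,\theta)\to0\quad\text{in }L^2(dr\,d\theta).
\]
This proves \eqref{eq:rad}. The energy of any free wave in $|x|<t-s$ tends
to zero as $t\to\infty$ and then $s\to\infty$. So an ordinary solution
scatters if and only if it disperses.

\smallskip
{\bf Step 3:} \emph{Proof of a).} Let $d=0$. Scattering data belong to
$\calG_1$. Conversely, for data in $\calG_1$ the energy in $r\le t-s$ stays
below $1$ for some $s<T_+$. This excludes the bubble of
Proposition~\ref{prop:bubble}, so the solution disperses. Hence the
scattering set is $\calG_1$, which is open and dense.

\smallskip
{\bf Step 4:} \emph{Proof of b).} Let $d=1$. By Baire's theorem,
$\bigcap_j\calG_j$ is a dense $G_\delta$ set. On it, $T_+=\infty$ and
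$\calM(\infty)\le4\pi$. Put $R(t)=t-s(t)$, where $s(t)\to\infty$ so slowly
that \eqref{eq:rad} holds on $r>R(t)$ and $u(t,R(t))\to\bS$. Then
\[
\pi\int_0^{R}(|u_t|^2+|b_-|^2)\,r\,dr=m(t,R)-2\pi\big(1-u_3(t,R)\big)\to0,
\]
and $m(t,R)\to4\pi$. Choose $\lambda(t)<R(t)$ with $u_3(t,\lambda)=0$, and
define $\sigma(t)$ by $Q_{\sigma(t)}(\lambda)=u(t,\lambda)$. Rescale and
rotate so that $\sigma=1$. The equation $u_r=-X/r+b_-$ shows that $u-Q_1$
tends to zero in $H^1$ on $[K^{-1},\min(K,R/\lambda)]$ for each $K$. Since
$u(t,R)\to\bS$, this forces $R/\lambda\to\infty$. As $Q_1$ carries the whole
energy $4\pi$, the convergence holds in the energy norm on $r\le R$.
Together with \eqref{eq:rad}, this is b).

\smallskip
{\bf Step 5:} \emph{Proof of c).} A solution which does not scatter does not
disperse. By Lemma~\ref{lem:bondi} c), this includes all data in $\calH_1$.
Proposition~\ref{prop:capture} with $s=0$ gives states with arbitrarily
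close data and a single collapse, at some time $t_*$. Before $t_*$ such a
state is the ordinary solution of its Cauchy problem. Since
$m(t_*,r)\ge4\pi$ for every $r>0$, that solution has no limit in $\calH$ as
$t\to t_*$. So $T_+=t_*<\infty$, and Theorem~\ref{Main} is proved. \qed

\begin{thebibliography}{DKMM}

\bibitem[BW]{BW} van den Berg, J.~B., Williams, J.~F., {\em (In-)stability
of singular equivariant solutions to the Landau--Lifshitz--Gilbert
equation}, European J. Appl. Math. 24 (2013), 921--948.

\bibitem[BCT]{BCT} Bizo\'n, P., Chmaj, T., Tabor, Z., {\em Formation of
singularities for equivariant $(2+1)$-dimensional wave maps into the
$2$-sphere}, Nonlinearity 14 (2001), 1041--1053.

\bibitem[Chr]{Chr} Christodoulou, D., {\em The instability of naked
singularities in the gravitational collapse of a scalar field}, Ann. of
Math. 149 (1999), 183--217.

\bibitem[CT]{CT} Christodoulou, D., Tahvildar-Zadeh, A.~S., {\em On the
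regularity of spherically symmetric wave maps}, Comm. Pure Appl. Math. 46
(1993), 1041--1091.

\bibitem[Col]{Col} Colbrook, M.~J., {\em Harmonic spheres and singularities
of critical wave maps}, arXiv:2612.25611.

\bibitem[CKLS]{CKLS} C\^ote, R., Kenig, C., Lawrie, A., Schlag, W., {\em
Characterization of large energy solutions of the equivariant wave map
problem: I}, Amer. J. Math. 137 (2015), 139--207.

\bibitem[CL]{CL} C\^ote, R., Laurent, C., {\em Concentration close to the
cone for linear waves}, arXiv:2109.08434.

\bibitem[DKMM]{DKMM} Duyckaerts, T., Kenig, C., Martel, Y., Merle, F., {\em
Soliton resolution for critical co-rotational wave maps and radial cubic
wave equation}, Comm. Math. Phys. 391 (2022), 779--871.

\bibitem[GV]{GV} Ginibre, J., Velo, G., {\em The Cauchy problem for the
$O(N)$, $\Compl P(N-1)$, and $G_\Compl(N,p)$ models}, Ann. Physics 142
(1982), 393--415.

\bibitem[Gu]{Gu} Gu, C.-H., {\em On the Cauchy problem for harmonic maps
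defined on two-dimensional Minkowski space}, Comm. Pure Appl. Math. 33
(1980), 727--737.

\bibitem[JL]{JL} Jendrej, J., Lawrie, A., {\em Soliton resolution for
energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38
(2025).

\bibitem[JLR]{JLR} Jendrej, J., Lawrie, A., Rodriguez, C., {\em Dynamics of
bubbling wave maps with prescribed radiation}, Ann. Sci. \'Ec. Norm.
Sup\'er. 55 (2022), 1135--1198.

\bibitem[Je]{Je} Jeong, U., {\em Quantized slow blow-up dynamics for the
energy-critical corotational wave map problem}, Anal. PDE 18 (2025).

\bibitem[Kim]{Kim} Kim, K., {\em Sharp universal rate for stable blow-up of
corotational wave maps}, arXiv:2202.11150.

\bibitem[KM]{KM} Krieger, J., Miao, S., {\em On the stability of blowup
solutions for the critical corotational wave-map problem}, Duke Math. J. 169
(2020), 435--532.

\bibitem[KMS]{KMS} Krieger, J., Miao, S., Schlag, W., {\em A stability
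theory beyond the co-rotational setting for critical wave maps blow up},
arXiv:2009.08843.

\bibitem[KST]{KST} Krieger, J., Schlag, W., Tataru, D., {\em Renormalization
and blow up for charge one equivariant critical wave maps}, Invent. Math.
171 (2008), 543--615.

\bibitem[LL]{LL} Landau, L.~D., Lifshitz, E.~M., {\em Mechanics}, third
edition, Pergamon Press, 1976.

\bibitem[LO]{LO} Lawrie, A., Oh, S.-J., {\em A refined threshold theorem for
$(1+2)$-dimensional wave maps into surfaces}, Comm. Math. Phys. 342 (2016),
989--999.

\bibitem[LSW]{LSW} Li, L., Shen, R., Wei, L., {\em Energy distribution of
solutions to defocusing semi-linear wave equation in two dimensional space},
arXiv:2104.13041.

\bibitem[MRR]{MRR} Merle, F., Rapha\"el, P., Rodnianski, I., {\em Blowup
dynamics for smooth data equivariant solutions to the critical
Schr\"odinger map problem}, Invent. Math. 193 (2013), 249--365.

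\bibitem[Pi]{Pi} Pillai, M., {\em Infinite time blow-up solutions to the
energy critical wave maps equation}, Mem. Amer. Math. Soc. 284 (2023).

\bibitem[RR]{RR} Rapha\"el, P., Rodnianski, I., {\em Stable blow up dynamics
for the critical co-rotational wave maps and equivariant Yang--Mills
problems}, Publ. Math. IH\'ES 115 (2012), 1--122.

\bibitem[RS]{RS} Rodnianski, I., Sterbenz, J., {\em On the formation of
singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172
(2010), 187--242.

\bibitem[Rod]{Rod} Rodriguez, C., {\em Threshold dynamics for corotational
wave maps}, Anal. PDE 14 (2021), 2123--2161; arXiv:1809.01745.

\bibitem[SZ]{SZ} Sara\c{c}, Y., Zuazua, E., {\em Sidewise control of 1-d
waves}, arXiv:2101.00473.

\bibitem[ShT]{ShT} Shatah, J., Tahvildar-Zadeh, A.~S., {\em Regularity of
harmonic maps from the Minkowski space into rotationally symmetric
manifolds}, Comm. Pure Appl. Math. 45 (1992), 947--971.

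\bibitem[StT]{StT} Sterbenz, J., Tataru, D., {\em Regularity of wave-maps in
dimension $2+1$}, Comm. Math. Phys. 298 (2010), 231--264.

\bibitem[Str]{Str} Struwe, M., {\em Equivariant wave maps in two space
dimensions}, Comm. Pure Appl. Math. 56 (2003), 815--823.

\bibitem[Tao]{Tao} Tao, T., {\em Global regularity of wave maps II. Small
energy in two dimensions}, Comm. Math. Phys. 224 (2001), 443--544.

\bibitem[Tat]{Tat} Tataru, D., {\em Rough solutions for the wave maps
equation}, Amer. J. Math. 127 (2005), 293--377.

\end{thebibliography}
\end{document}
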